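\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cK}{\mathcal K}
\newcommand{\av}[1]{\langle #1\rangle}
\def\eps{\varepsilon}
\numberwithin{equation}{section}

\title[Finite index solutions of fractional overdetermined problems]
{Finite index solutions of fractional overdetermined problems\\
in dimensions two and three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the entire solutions of finite Morse index of the fractional
one-phase problem and of the fractional Serrin problem. Their positivity set
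is a half-space, a ball, or the exterior of a ball. This holds in the plane
for every order $s\in(0,1)$, and in $\R^3$ for $s\le 6/7$, which includes the
thin one-phase problem $s=1/2$. In the same range, stable free boundaries
satisfy universal curvature estimates.
\end{abstract}

\maketitle

\section{Introduction}

This paper uses the second shape derivative to classify critical shapes for
the fractional Laplacian, without assuming that they are bounded, symmetric
or minimizing. Let $s\in(0,1)$ and $c\ge0$, and consider the problem
\begin{equation}\label{eq:problem}
 (-\Delta)^su=c\ \text{ in }\Omega=\{u>0\},\qquad
 u=0\ \text{ in }\R^n\setminus\Omega,\qquad
 u/d^s=1\ \text{ on }\partial\Omega,
\end{equation}
where $d$ is the distance to $\R^n\setminus\Omega$. By a \emph{solution} we
mean a continuous $u\ge0$ with $(1+|x|)^{-n-2s}u\in L^1(\R^n)$, such that
$\Omega$ is an open set with non-empty $C^\infty$ boundary. For $c=0$,
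\eqref{eq:problem} is the fractional, or thin, one-phase problem of
\cite{CRS}. For $c>0$ it is Serrin's problem, which describes the critical
points of the fractional torsional rigidity under a volume constraint. There
are three basic solutions, the radii and the constant $a$ being fixed by the
free boundary condition:
\begin{enumerate}
\item[(i)] $\Omega$ is a half-space, $c=0$ and $u=d^s$;
\item[(ii)] $\Omega$ is a ball and $u/c$ is its torsion function;
\item[(iii)] $\Omega$ is the exterior of a ball, $c=0$, and $1-u/a$ is the
capacitary potential of the ball.
\end{enumerate}

The second variation was computed by Fern\'andez-Real and Ros-Oton \cite{FR}
for the one-phase problem, and by Goldman, Novaga and Ruffini \cite{GNR} for
the torsion with $s=1/2$. At a solution of \eqref{eq:problem} it is a
positive multiple of
\begin{equation}\label{eq:hessian}
 \int_{\partial\Omega}\Big\{-f\,\mathcal D_\Omega f
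 +\frac{1+s}{s}\,\kappa f^2\Big\}.
\end{equation}
Here $f$ is the normal velocity, $u=d^s+\kappa d^{1+s}+\dots$, and
$\mathcal D_\Omega$ is the Dirichlet-to-Neumann operator for large
$s$-harmonic functions, which behave like
$fd^{s-1}+(\mathcal D_\Omega f)d^s+\dots$ at the boundary. Stability and the
Morse index refer to this form, see Definition~\ref{def:index}.

For the classical one-phase problem much is known. In the plane the solutions
of finite index are classified \cite{BK,Tr}, and they include the double
hairpin. Stable solutions are one-dimensional in $\R^3$ \cite{CFFS} and in
$\R^4$ \cite{FS}, and solutions of finite index in $\R^3$ are axially
symmetric \cite{FFS}. For $s<1$ the literature deals with minimizers, which
are flat in the plane \cite{DS,EKPSS}, and with stable cones, which are flat
in the plane and, under axial symmetry, up to dimension five \cite{FR}. Our
main result shows that the fractional problem is more rigid than the
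classical one: no analogue of the double hairpin or of the catenoid has
finite index. We assume throughout that
\begin{equation}\label{eq:range}
 n=2\ \text{ and }\ 0<s<1,\qquad\text{or}\qquad
 n=3\ \text{ and }\ 0<s\le\tfrac67 .
\end{equation}

\begin{theorem}\label{thm:main}
Every solution of \eqref{eq:problem} with finite Morse index is one of
{\rm(i)}, {\rm(ii)}, {\rm(iii)}.
\end{theorem}

No assumption is made on the topology, the curvature or the growth of
$\partial\Omega$. When $\partial\Omega$ is bounded the conclusion is known,
by the method of moving planes \cite{FJ,SV}. The unbounded case rests on an
a priori estimate.

\begin{theorem}\label{thm:curvature}
There is $C=C(n,s)$ with the following property. If a solution of
\eqref{eq:problem} is stable in $B_R(x)$, with $x\in\partial\Omega$, then
$cR^s\le C$, and $\partial\Omega\cap B_{R/C}(x)$ is a single graph whose
curvature is at most $C/R$. In particular, the only stable solutions are
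those in {\rm(i)}.
\end{theorem}

The bound $s\le6/7$ is used only to classify stable cones in $\R^3$
(Proposition~\ref{prop:cones}). We expect both theorems to hold for $n=3$ and
$6/7<s<1$ as well, but we do not prove this.

\subsection{Strategy of the proof}

A stable solution, unlike a minimizer, has no a priori density bounds for its
two phases. It could contain very small holes, very small components or very
thin walls, which disappear in a blow-down. We show that each such feature,
of size $\rho$, contributes at least a multiple of $\rho^{n-2}$ to the
stability inequality. This bounds the sum of their sizes, hence their
capacity, and gives a decay estimate that rules them out. Testing stability
with $|\partial_eu|$ follows \cite{CSV}, and the decay argument is modelled
on the density estimates of \cite{CCS}. Dimension reduction then leaves us
with cones.

For cones in $\R^3$ we use the Gauss--Bonnet formula, as Caffarelli, Jerison
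and Kenig \cite{CJK} did for $s=1$. Their proof needs the convexity of the
zero set, which is not available here. Two facts replace it. First,
$(-\Delta)^su$ is a large $(1-s)$-harmonic function in the complement of
$\Omega$. This expresses the potential in \eqref{eq:hessian} through the
curvature and a Dirichlet-to-Neumann operator of the complement. Second,
large solutions on $\Sp^2$ have an explicit subsolution, built from the
harmonic measure of hyperbolic space. Together they bound the positive part
of the curvature pointwise by a quantity that stability controls. The Gauss
image of the free boundary is then shorter than $2\pi$, and so lies in a
hemisphere. The corresponding classification of stable nonlocal minimal cones
was obtained recently in \cite{smin}.

\subsection*{Organisation of the paper}
Section~\ref{sec:prelim} sets up the second variation in the extension.
Section~\ref{sec:cones} treats cones. Theorems~\ref{thm:curvature}
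and~\ref{thm:main} are proved in Sections~\ref{sec:curv} and~\ref{sec:main}.

\section{Preliminaries on the second variation}\label{sec:prelim}

\subsection{The extension}
We write $X=(x,y)\in\R^n\times[0,\infty)$ and identify $\R^n$ with $\{y=0\}$.
Balls $B_r(x)$ are half-balls centred on $\R^n$, and
$\Omega^c=\R^n\setminus\overline\Omega$. Set
\[
 L=\Delta+\frac{1-2s}{y}\,\partial_y,\qquad dm=k_sy^{1-2s}dX,\qquad
 k_s=\frac{2^{2s-1}\Gamma(s)}{\Gamma(1-s)} .
\]
On hypersurfaces, $dm$ denotes the area with the same weight. Let $\tilde U$
be the Poisson extension of $u$, so that $L\tilde U=0$ and
$-k_sy^{1-2s}\tilde U_y\to(-\Delta)^su$ as $y\to0$ \cite{CS}. Then
\[
 U=\tilde U+\frac{c}{2sk_s}\,y^{2s}\ge0
\]
solves $LU=0$ with the \emph{mixed conditions}: $y^{1-2s}U_y=0$ on $\Omega$
and $U=0$ on $\Omega^c$. It is a critical point of
$\int|\nabla U|^2dm+\Gamma(1+s)^2|\{U(\cdot,0)>0\}|$.

Let $t$ be the signed distance to $\partial\Omega$, positive in $\Omega$. Let
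$\nu=\nabla t$ be the inner normal and $h=\Delta t$ the mean curvature of
$\partial\Omega$, so that $h>0$ for the exterior of a ball. Put
\[
 r=\sqrt{t^2+y^2},\qquad T=\frac tr,\qquad
 U_0=\Big(\frac{r+t}2\Big)^s,\qquad \phi=\frac{U_0}r=\frac1s\,\partial_tU_0 .
\]
Let $\av{\cdot}$ be the mean with respect to the probability measure $d\pi$
on $(-1,1)$ proportional to $(1+T)^s(1-T)^{-s}dT$. In the $(t,y)$ half-plane
we have, with $Z=\Gamma(s)\Gamma(1+s)$,
\begin{equation}\label{eq:phi}
 k_sy^{1-2s}\phi^2\,dt\,dy=Z\,d\pi(T)\,dr,\qquad
 |\nabla\phi|^2=\frac{b\,\phi^2}{r^2},\qquad b=(1-s)^2+s^2\frac{1-T}{1+T}.
\end{equation}
Beta integrals give
\begin{equation}\label{eq:moments}
 \av T=s,\qquad \av b=1-s,\qquad \av{Tb}=0,\qquad \av{T^2(2-s+b)}=1 .
\end{equation}

We use the Schauder estimates in slit domains of \cite[Sections~3--4]{JN}.
Suppose that, near $\partial\Omega$, a function $W$ has finite energy and
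satisfies the mixed conditions, and that $LW/\phi$ has a Taylor expansion in
$(x,r)$. Then so does $W/U_0$. These expansions can be differentiated, by
interior estimates at scale $r$. In particular
\begin{equation}\label{eq:expansion}
 U=U_0\big(1+\alpha t+\beta r+O(r^2)\big),\qquad \alpha+\beta/s=-h/2,
\end{equation}
where $\alpha,\beta$ are smooth functions on $\partial\Omega$. The relation
between them follows from $LU=0$, since $LU_0$, $L(U_0t)$ and $L(U_0r)$ equal
$sh\phi$, $2s\phi$ and $2\phi$ to leading order. Define
\[
 \Pi=-\big(s\alpha+2\beta+\alpha/s\big).
\]

\subsection{The quadratic form}
Let $\cK$ be the space of compactly supported functions $\Phi$ which vanish
on $\Omega^c$, belong to $H^1(dm)$ away from $\partial\Omega$, and satisfy
$\Phi-f\phi\in H^1(dm)$ near $\partial\Omega$ for some
$f\in C_c^\infty(\partial\Omega)$, extended constantly along normals. We call
$f$ the \emph{trace} of $\Phi$. Set
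\begin{equation}\label{eq:form}
 \cE(\Phi)=\lim_{\eps\to0}\Big\{\int_{r>\eps}|\nabla\Phi|^2dm
 -\frac{1-s}\eps\int_{r=\eps}\Phi^2dm\Big\},\qquad
 \cQ(\Phi)=\cE(\Phi)-Z\int_{\partial\Omega}\Pi f^2 .
\end{equation}
For $f\phi$ the limit exists by \eqref{eq:phi} and \eqref{eq:moments}. The
terms containing $\Psi=\Phi-f\phi$ converge after an integration by parts,
because $L(f\phi)=O(\phi/r)$ and $\Psi/r\in L^2(dm)$ near $\partial\Omega$.
The latter follows from the Poincar\'e inequality in the angular variable.

We call $\Phi$ \emph{regular} if $\Phi=\phi\,(f+rG+o(r))$ near
$\partial\Omega$, where $G$ is a bounded function of the boundary point and
of $T$, and the expansion can be differentiated in $r$. In this case
$\partial_r\Phi=(s-1)\Phi/r+\phi\,(G+o(1))$. Hence, for $\Phi'\in\cK$ with
trace $f'$,
\begin{equation}\label{eq:green}
 \cE(\Phi,\Phi')=-\int\Phi'L\Phi\,dm
 -\int_\Omega\Phi'\,k_sy^{1-2s}\Phi_y-Z\int_{\partial\Omega}f'\av G ,
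\end{equation}
the first integral being a limit over $\{r>\eps\}$. By \eqref{eq:expansion},
for $e\in\R^n$,
\[
 \partial_eU=s\,(\nu\cdot e)\,\phi\,(1+rG_*)+O(r^2\phi),\qquad
 G_*=(\alpha+\beta/s)T+\beta+\alpha/s,\qquad \av{G_*}=-\Pi .
\]
Therefore, for every smooth cutoff $\eta$,
\begin{equation}\label{eq:jacobi}
 \cQ(\partial_eU,\cdot)=0,\qquad
 \cQ(\eta\,\partial_eU)=\int(\partial_eU)^2|\nabla\eta|^2dm .
\end{equation}

\begin{definition}\label{def:index}
A solution is \emph{stable} in a relatively open subset of the closed
half-space if $\cQ(\Phi)\ge0$ for all $\Phi\in\cK$ supported there. Its
\emph{Morse index} is the supremum of the dimensions of the subspaces of
$\cK$ on which $\cQ$ is negative definite.
\end{definition}

\begin{remark}
The form $\cQ$ is the extension of \eqref{eq:hessian} to the half-space. For
a given trace $f$, it is minimized by the solution of $L\Phi=0$ with the
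mixed conditions. For this solution $\Phi-f\partial_\nu U/s$ has finite
energy near $\partial\Omega$, so $G-fG_*$ does not depend on $T$. Its value
at $T=1$ is $\mathcal D_\Omega f-(1+s)\kappa f/s$. By \eqref{eq:green},
$\cQ(\Phi)$ is $Z$ times \eqref{eq:hessian}.
\end{remark}

The next quantity measures the failure of $U$ to be monotone. For an open
set $O$ let
\[
 \mu(O)=\int_{\Sp^{n-1}}\ \sup_{\zeta\in C_c^\infty(O\cap\{y>0\})}
 \int\big(2|\partial_eU|\,L\zeta-|\nabla\zeta|^2\big)\,dm\ de .
\]
It is nonnegative, superadditive on disjoint sets, and scales like a length
to the power $n-2$. By Fatou's lemma it is lower semicontinuous under locally
uniform convergence of $U$.

\begin{lemma}\label{lem:mu}
If $U$ is stable near the support of $\eta$ and $\eta=1$ on $O$, then
\begin{equation}\label{eq:mu}
 \mu(O)\le C\int|\nabla_xU|^2|\nabla\eta|^2dm .
\end{equation}
If $\mu$ vanishes identically, then $U$ is a function of $(x\cdot e,y)$,
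nondecreasing in $x\cdot e$, for some $e$.
\end{lemma}

\begin{proof}
Let $\Theta=|(\partial_eU,\eps\nabla_xU)|$. Its trace is smooth and positive,
and $\eta\Theta\in\cK$. Taking the modulus of a vector decreases the gradient
term in \eqref{eq:form} and preserves the other two. So \eqref{eq:jacobi}
gives $\cQ(\eta\Theta)\le\int\Theta^2|\nabla\eta|^2dm$. Expanding
$\cQ(\eta\Theta+\zeta)\ge0$ and letting $\eps\to0$ proves \eqref{eq:mu}.

If $\mu\equiv0$, then $L|\partial_eU|=0$ in $\{y>0\}$ for a.e.\ $e$. By the
strong maximum principle, and by continuity in $e$, no derivative
$\partial_eU$ changes sign. Hence all values of $\nabla_xU$ are nonnegative
multiples of one vector.
\end{proof}

\subsection{Duality}
A dagger marks the objects obtained when $(s,\Omega)$ is replaced by
$(1-s,\Omega^c)$.

\begin{lemma}\label{lem:dual}
The function $V=2^{2s-1}s^{-1}y^{1-2s}U_y$ solves $L^\dagger V=0$ with the
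mixed conditions of $\Omega^c$. It is regular with trace $1$, and its
coefficient $G^\dagger$ satisfies
\begin{equation}\label{eq:dual}
 \Pi=h+\frac{1-s}s\,\av{G^\dagger}^\dagger .
\end{equation}
\end{lemma}

\begin{proof}
We have $V=0$ on $\Omega$. Moreover $y^{2s-1}V_y$ is a multiple of
$\Delta_xU$, which gives the equation and the condition on $\Omega^c$.
Differentiating \eqref{eq:expansion} in $y$, we find
\[
 V=\phi^\dagger\big(1+rG^\dagger+O(r^2)\big),\qquad
 G^\dagger=(\alpha+\beta/s)T+(1+1/s)\beta .
\]
Since $T^\dagger=-T$, we have $\av T^\dagger=s-1$, and so
$\av{G^\dagger}^\dagger=2\beta-(1-s)\alpha$. Now \eqref{eq:dual} follows from
$h=-2\alpha-2\beta/s$.
\end{proof}

\section{Stable cones}\label{sec:cones}

\begin{proposition}\label{prop:cones}
Let $U$ be homogeneous of degree $s$. Assume that, away from the origin, it
is a stable solution with smooth non-empty free boundary. Then $\Omega$ is a
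half-space and $U=U_0$.
\end{proposition}

For $n=2$ this is in \cite{FR}. It also follows from Lemma~\ref{lem:mu} with
logarithmic cutoffs at $0$ and at infinity, because
$\int_{B_R}|\nabla_xU|^2dm=CR^2$. In the rest of the section $n=3$ and
$s\le6/7$.

\subsection{Reduction to the hemisphere}
Let $S=\{|X|=1,\ y>0\}$, $D=\Omega\cap\Sp^2$ and $\Sigma=\partial D$, and let
$\|\cdot\|$ be the norm of $L^2(S,dm)$. Define $A$ on $S$ by
$A\Phi=-L(|X|^{s-1}\Phi)$. In this section $\cK$, $\cE$ and $\cQ$ are defined
on $S$, with $|\nabla_S\Phi|^2+(1-s)(2-s)\Phi^2$ in place of $|\nabla\Phi|^2$.
Then \eqref{eq:green} holds with $A$ in place of $-L$, and
$\cQ(\partial_eU,\cdot)=0$. Testing stability with
$|X|^{s-3/2}\zeta(\eps\log|X|)\Phi$ and letting $\eps\to0$, we obtain
\begin{equation}\label{eq:stable}
 \cQ(\Phi)+\tfrac14\|\Phi\|^2\ge0\qquad(\Phi\in\cK).
\end{equation}

Let $\cK_0\subset\cK$ consist of the functions with zero trace. Since $U>0$
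and $AU=2U$, the first eigenvalue of $\cE$ on $\cK_0$ is $2$:
\begin{equation}\label{eq:gap}
 \cE(\Psi)\ge2\|\Psi\|^2\qquad(\Psi\in\cK_0).
\end{equation}
This eigenvalue is strictly decreasing in $D$ and equals $2$ for a
hemisphere. It does not increase if $D$ is replaced by a cap of the same
area, as one sees by symmetrizing on each sphere $\{y=\text{const}\}$.
Consequently
\begin{equation}\label{eq:FK}
 |D|\ge2\pi,\qquad\text{and $\Sigma$ is not contained in an open hemisphere.}
\end{equation}
By the Gauss--Bonnet formula,
\begin{equation}\label{eq:GB}
 \bar h:=\int_\Sigma h=|D|-2\pi\chi(D).
\end{equation}

There is a regular $Q\in\cK$ with trace $1$ which solves $AQ=0$ with the
mixed conditions. To construct it, cut off $\partial_\nu U/s$ near $\Sigma$
and correct by an element of $\cK_0$. Every regular subsolution $\Phi$ with
trace at most $1$ satisfies $\Phi\le Q$. Indeed, $(\Phi-(1+\eps)Q)_+$ vanishes
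near $\Sigma$, and hence everywhere, because $\cE$ is positive on $\cK_0$.
This positivity holds for every order and every smooth $D$.

\subsection{A subsolution}
With the metric $y^{-2}g_S$ the hemisphere $S$ is hyperbolic space, and
$\Sp^2$ is its ideal boundary. Let $dv$ and $\Delta_H$ be its volume and its
Laplacian. We have $y=1/\cosh\varrho$, where $\varrho$ is the distance from
the pole of $S$, and
\begin{equation}\label{eq:conformal}
 A(y^{s-1}W)=-y^{s-3}\big(\Delta_HW+(1-s^2)W\big).
\end{equation}
Let $\omega$ be the bounded $\Delta_H$-harmonic function with boundary values
$\mathbf 1_D$. Define
\[
 \tanh\theta=2\omega-1,\qquad q=|\nabla\theta|_H^2,\qquad
 \Phi_D=\frac{y^{s-1}e^{s\theta}}{2^s\cosh\theta},
\]
and let $\gamma(\theta)$ be the probability density on $\R$ proportional to
$e^{2s\theta}/\cosh^2\theta$.

\begin{lemma}\label{lem:sub}
We have $q\le1$. The function $\Phi_D$ is a regular subsolution with trace
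$1$ and $\av G=0$, and
\begin{equation}\label{eq:subenergy}
 \cE(\Phi_D)=-Z(1-s^2)\int\gamma\,(1-q)\,dv,\qquad
 \|\Phi_D\|^2=Z\int\gamma\,y^2\,dv .
\end{equation}
\end{lemma}

\begin{proof}
At the pole, $\omega=|D|/4\pi$ and
$\nabla\omega=\frac1{2\pi}\int_D\sigma\,d\sigma$. For a given area this
gradient is largest for a cap, so $|\nabla\omega|_H\le2\omega(1-\omega)$. The
same holds at every point by M\"obius invariance, and it means that $q\le1$.
From $\Delta_H\tanh\theta=0$ we get $\Delta_H\theta=2q\tanh\theta$. Then
\eqref{eq:conformal} gives
\[
 A\Phi_D=-(1-s^2)\,y^{-2}(1-q)\,\Phi_D\le0 .
\]
The function $\Phi_D$ is a multiple of
$y^{s-1}\omega^{(1+s)/2}(1-\omega)^{(1-s)/2}$. The quotients $(1-\omega)/y^2$
near $D$ and $\omega/y^2$ near $\Sp^2\setminus\overline D$ are positive, smooth
and even in $y$. Thus the mixed conditions hold.

Note that $\Phi_D$ is the function $\phi$ evaluated at $(y\sinh\theta,y)$
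instead of $(t,y)$. For the cap $\{x_3>a\}$,
\[
 y\sinh\theta=\frac{x_3-a}{\sqrt{1-a^2}}=t+\frac h2r^2+O(r^4).
\]
Since $\partial_t\phi=(s-T)\phi/r$, this gives $G=h(s-T)/2$, whose mean is
zero. A general $D$ differs from its osculating cap at $x\in\Sigma$ by a set
whose width is $O(\xi^3)$ at distance $\xi$ from $x$. The Poisson kernel is
comparable to $y^2|X-\sigma|^{-4}$. Hence, on the half-disc normal to $\Sigma$
at $x$, the two harmonic measures differ by $O(y^2|\log r|)$, while
$\min(\omega,1-\omega)\ge y^2/(Cr^2)$. The two functions $\theta$ therefore
differ by $O(r^2|\log r|)$, with the corresponding bounds for derivatives,
and $G$ is the same. Finally \eqref{eq:subenergy} follows from
\eqref{eq:green} and $\Phi_D^2\,dm=Z\gamma y^2dv$.
\end{proof}

\begin{lemma}\label{lem:pointwise}
On $\Sigma$ we have $\Pi\ge h$. Moreover $\cQ(Q)=-Z\int_\Sigma P$ for a
function $P\ge\max(h,0)$.
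\end{lemma}

\begin{proof}
The function $V$ of Lemma~\ref{lem:dual} is homogeneous of degree $(1-s)-1$,
so $A^\dagger V=0$. Lemma~\ref{lem:sub} holds for every order and every
smooth set, so $V$ lies above the subsolution associated with
$(1-s,\Sp^2\setminus\overline D)$. Both have trace $1$. Hence
$\av{G^\dagger}^\dagger\ge0$, and $\Pi\ge h$ by \eqref{eq:dual}.

Let $G_Q$ be the coefficient of $Q$ and $P=\Pi+\av{G_Q}$. The formula for
$\cQ(Q)$ is \eqref{eq:green}. From $Q\ge\Phi_D$ we get $\av{G_Q}\ge0$, so
$P\ge h$. For $x\in\Sigma$ and $e=\nu(x)$ we also have $Q\ge\partial_eU/s$,
and the two traces agree at $x$. Thus $\av{G_Q}\ge\av{G_*}=-\Pi$ at $x$, that
is, $P(x)\ge0$.
\end{proof}

\subsection{The topology of the cone}

\begin{lemma}\label{lem:euler}
We have $\chi(D)\ge1$.
\end{lemma}

\begin{proof}
Insert $\Phi_D$ in \eqref{eq:stable}. Since $\Pi\ge h$ and
$1-s^2\ge\frac14\ge\frac14y^2$, \eqref{eq:subenergy} gives
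\[
 \bar h\le\frac14\int\gamma\,q\,y^2\,dv .
\]
Let $\Xi(\omega)$ be the concave function on $[0,1]$ with $\Xi(0)=\Xi(1)=0$
and $-\Xi''=\gamma/(2\omega(1-\omega))^2$. Then
$-\Delta_H\Xi(\omega)=\gamma q$, and
\[
 \Xi(\tfrac12)=\frac12\int_\R\frac{\gamma\,d\theta}{2\max(\omega,1-\omega)}
 \le\frac12 .
\]
We have $\Delta_Hy^2=-6y^4$ and $\int y^4dv=4\pi/3$. By the mean value
property, the mean of $\omega$ with respect to $y^4dv$ is
$\omega_0=|D|/4\pi\ge\frac12$. Integrate by parts on large balls. The boundary
terms tend to zero, since $\Xi$ and $\omega(1-\omega)\Xi'$ vanish at $0$ and
$1$. By Jensen's inequality and concavity,
\[
 \int\gamma\,q\,y^2\,dv=6\int\Xi(\omega)\,y^4\,dv\le8\pi\,\Xi(\omega_0)
 \le16\pi\omega_0\,\Xi(\tfrac12)\le2|D| .
\]
Thus $\bar h\le|D|/2$, and \eqref{eq:GB} gives $\chi(D)>0$.
\end{proof}

\begin{lemma}\label{lem:connected}
The set $D$ is connected.
\end{lemma}

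\begin{proof}
Otherwise $u=u_1+u_2$, where $u_1,u_2\not\equiv0$ are the restrictions of $u$
to complementary unions of components. We translate the two parts in opposite
directions, as in Earnshaw's theorem. Choose $c_1,c_2>0$ with $c_1+c_2=1$ such
that $g=c_1u_1-c_2u_2$ has zero mean on $\Sp^2$, and let $F$ be the Poisson
extension of $g$. Off the support of $u_i$ set
\[
 S_i(x)=-(-\Delta)^su_i(x)=c_{3,s}\int\frac{u_i(z)}{|x-z|^{3+2s}}\,dz .
\]
Then $(-\Delta)^sg$ equals $S_2$ on $\{u_1>0\}$ and $-S_1$ on $\{u_2>0\}$, and
\[
 I:=\int_{\Sp^2}g\,(-\Delta)^sg=\int_{\Sp^2}u_1S_2=\int_{\Sp^2}u_2S_1>0 .
\]
Near each point of $\Sigma$, $F$ is a multiple of $U$ plus $y^{2s}$ times a
smooth function. So $\partial_iF$ is regular with $\av G=-\Pi f$. A vector
field $Y$ of degree $-1$ satisfies
$\int_{\Sp^2}\operatorname{div}Y=\int_{\Sp^2}Y\cdot x$. Applying this to
$u_1\nabla S_2$ and $u_2\nabla S_1$, and using \eqref{eq:green}, we get
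\begin{equation}\label{eq:earnshaw}
 \sum_{i=1}^3\cQ(\partial_iF)=\int_D\nabla g\cdot\nabla(-\Delta)^sg
 =-sI-\int_{\Sp^2}\big(c_1u_1\Delta S_2+c_2u_2\Delta S_1\big).
\end{equation}

\emph{The gain.} For $x,\sigma\in\Sp^2$ let $w=1-x\cdot\sigma\le2$. Integrate
along the ray $z=e^\tau\sigma$, substituting $2\sinh(\tau/2)$ for $\tau$. With
one and the same constant $C_s>0$, this gives
\[
 S_i(x)=C_s\int_{\Sp^2}\frac{s+w}{s\,w^{1+s}}\,u_i\,d\sigma,\qquad
 \Delta S_i(x)=C_s\int_{\Sp^2}\frac{2(1+s)^2}{w^{2+s}}\,u_i\,d\sigma .
\]
Hence
$\Delta S_i\ge\frac{s(1+s)^2}{2+s}S_i\ge s(\frac12+\frac34s)S_i$. By
\eqref{eq:stable} and \eqref{eq:earnshaw},
\begin{equation}\label{eq:gain}
 \|\nabla_xF\|^2\ge s\,(6+3s)\,I .
\end{equation}

\emph{The cost.} For a spherical harmonic $Y$ of degree $\ell$ one has the
classical formula $(-\Delta)^s(|x|^pY)=e_\ell(p)|x|^{p-2s}Y$, where
\[
 e_\ell(p)=4^s\,
 \frac{\Gamma(\frac{\ell-p+2s}2)\,\Gamma(\frac{\ell+p+3}2)}
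 {\Gamma(\frac{\ell-p}2)\,\Gamma(\frac{\ell+p+3-2s}2)} .
\]
In particular,
\[
 e_\ell(s-1)=\frac{\Gamma(\ell+1+s)}{\Gamma(\ell+1-s)},\qquad
 \frac{e_\ell(s)}{e_\ell(s-1)}=\frac{(\ell+1+s)(\ell-s)}{(\ell+1-s)(\ell+s)} .
\]
Let $\int_{\Sp^2}Y^2=1$. Then $e_\ell(p)$ is the minimum of
$\|\nabla_SW\|^2-p(p+3-2s)\|W\|^2$ among extensions $W$ of $Y$.
Differentiating at $p=s-1$, we see that the Poisson extension of $|x|^{s-1}Y$
has squared norm $-e_\ell'(s-1)=\lambda_\ell\,e_\ell(s-1)$, where
\[
 \lambda_\ell=\sum_{j\ge0}\frac{(-1)^j\,2s}{(\ell+1+j)^2-s^2}
 \le\frac{2s}{(\ell+1)^2-s^2} .
\]
On $\Sp^2$, the field $\nabla(|x|^sY)$ has components of degrees $\ell-1$ and
$\ell+1$. Their squared norms are $\ell(\ell+1+s)^2/(2\ell+1)$ and
$(\ell+1)(\ell-s)^2/(2\ell+1)$. Let $g_\ell$ be the projections of $g$ on
spherical harmonics, and $I_\ell=e_\ell(s)\int_{\Sp^2}g_\ell^2$. Then
$I=\sum_{\ell\ge1}I_\ell$ with $I_\ell\ge0$. By rotation invariance,
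$\|\nabla_xF\|^2=\sum_{\ell\ge1}\iota_\ell I_\ell$, where
\[
 \iota_\ell=\frac{\ell\,((\ell+1)^2-s^2)\,\lambda_{\ell-1}
 +(\ell+1)(\ell^2-s^2)\,\lambda_{\ell+1}}{2\ell+1} .
\]
The bound on $\lambda_\ell$ gives $\iota_\ell\le\frac{10}3s$ for $\ell\ge2$,
and $\iota_1\le s\big(\frac2{1-s^2}+\frac{22}{27}\big)$. The inequality
$\frac2{1-s^2}+\frac{22}{27}<6+3s$ holds at $s=0$ and at $s=\frac67$, and
hence in between by convexity. This contradicts \eqref{eq:gain}.
\end{proof}

\subsection{The case of a disc}
By the last two lemmas $\Sigma$ is a single closed curve, and
$\bar h=|D|-2\pi\in[0,2\pi)$. We shall use Horn's lemma \cite{Ho}: a closed
curve on $\Sp^2$ of length less than $2\pi$ lies in an open hemisphere.
Together with \eqref{eq:FK} it gives $|\Sigma|\ge2\pi$. Also by \eqref{eq:FK},
the signed distance $\xi$ to $\Sigma$ in $\Sp^2$ satisfies $|\xi|\le\pi/2$.
Thus $t=\sqrt{1-y^2}\sin\xi$ on $S$, and $\phi\in\cK$ has trace $1$.

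\begin{lemma}\label{lem:parallel}
We have $\cE(\phi)+\|\phi\|^2\le Z\,(2\pi+2\bar h)$.
\end{lemma}

\begin{proof}
Let $\Lambda(\xi)$ be the length of the curve at signed distance $\xi$ from
$\Sigma$, and $\Lambda_0(\xi)=|\Sigma|\cos\xi+\bar h\sin\xi$. These functions
agree near $\xi=0$. The inner parallel sets $D_\xi$ of a disc have simply
connected components. As long as $D_\xi\neq\emptyset$, the Fiala--Hartman
inequality \cite{Ha}, \cite[Chapter~4]{SST} gives $\Lambda'\le|D_\xi|-2\pi$ in
the sense of distributions, while $|D_\xi|'=-\Lambda$. Integrating this
system, and doing the same for the complementary disc, we obtain
\begin{equation}\label{eq:hartman}
 \Lambda\le\max(\Lambda_0,0)\qquad\text{a.e.\ on }(-\pi/2,\pi/2).
\end{equation}

By \eqref{eq:phi}, the integrand of $\cE(\phi)+\|\phi\|^2$ is
\[
 Z\Big(2-s+\frac b{r^2}\Big)\frac{\Lambda(\xi)}{\cos\xi}\,d\pi(T)\,dr,
 \qquad 0<r<1,\qquad \tan\xi=\frac{rT}{\sqrt{1-r^2}} .
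\]
If $\Lambda$ is replaced by $\Lambda_0$, the limit in \eqref{eq:form} is
$Z(|\Sigma|+s\bar h)$, by \eqref{eq:moments}. In the difference we change
variable from $r$ to $\xi$, using $r^2=\sin^2\xi/M$ with
$M=T^2+(1-T^2)\sin^2\xi$. This gives
\begin{gather*}
 Z^{-1}\big(\cE(\phi)+\|\phi\|^2\big)
 =|\Sigma|+s\bar h-\int_{-\pi/2}^{\pi/2}k\,(\Lambda_0-\Lambda)\,d\xi,\\
 k(\xi)=\Big\langle\mathbf 1_{\{T\xi>0\}}\,T^2
 \Big(\frac{2-s}{M^{3/2}}+\frac b{M^{1/2}\sin^2\xi}\Big)\Big\rangle .
\end{gather*}
On each half-interval $k$ decreases in $|\xi|$. By \eqref{eq:moments}, its
values $k_\pm=k(\pm\pi/2)$ satisfy $k_++k_-=1$. The integral of
$\Lambda_0-\Lambda$ over each half-interval is $|\Sigma|-2\pi$. So the
constants $k_\pm$ contribute exactly $|\Sigma|-2\pi$ to the last integral.

It remains to treat $k-k_\pm\ge0$. By \eqref{eq:hartman} and
$|\Sigma|\ge\bar h$, the function $\Lambda_0-\Lambda$ can be negative only for
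$\xi<-\pi/4$, where it is at least $-\bar h\,(|\sin\xi|-\cos\xi)$. There
$k-k_-\le(2\sqrt2-1)k_-\le2$. The remaining contribution is therefore at
least $-2(\sqrt2-1)\bar h\ge-\bar h$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cones}]
Let $p=\int_\Sigma P$ and $\Psi=\phi-Q\in\cK_0$. Since $\cQ(Q,\Psi)=0$, we
have $\cQ(\phi)=-Zp+\cE(\Psi)$. Apply \eqref{eq:stable} to
$Q+\frac13\Psi=\phi-\frac23\Psi$, and then use \eqref{eq:gap}:
\[
 Zp\le\tfrac19\cE(\Psi)+\tfrac14\|\phi-\tfrac23\Psi\|^2
 <\tfrac19\cE(\Psi)+\tfrac13\|\phi\|^2+\tfrac49\|\Psi\|^2
 \le\tfrac13\big(\cE(\Psi)+\|\phi\|^2\big).
\]
The middle inequality is strict because $\phi$ is not a multiple of $\Psi$.
By $\Pi\ge h$ and Lemma~\ref{lem:parallel},
\[
 2Zp<\cQ(\phi)+\|\phi\|^2\le Z\,(2\pi+\bar h).
\]
Lemma~\ref{lem:pointwise} now yields
\[
 \int_\Sigma|h|=2\int_\Sigma h_+-\bar h\le2p-\bar h<2\pi .
\]
The left-hand side is the length of the closed curve $\nu:\Sigma\to\Sp^2$. By
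Horn's lemma there is $e$ with $\nu\cdot e>0$ on $\Sigma$. By comparison,
$\partial_eU\ge Q/C>0$, and $\psi=\partial_{e'}U/\partial_eU$ is bounded for
every $e'$. Then
\[
 0=\cQ(\partial_{e'}U)-\cQ(\partial_eU,\psi^2\partial_eU)
 =\int_S(\partial_eU)^2|\nabla_S\psi|^2dm .
\]
So $\psi$ is constant for every $e'$, and $\nu$ is constant. Hence $D$ is a
hemisphere, and $U=U_0$ because the first eigenvalue is simple.
\end{proof}

\section{Proof of Theorem~\ref{thm:curvature}}\label{sec:curv}

Constants in this section depend only on $n$ and $s$. Problem
\eqref{eq:problem} is invariant under $u\mapsto\lambda^{-s}u(\lambda\,\cdot)$,
$c\mapsto\lambda^sc$. We set
\[
 N(x,r)=r^{-n}\int_{B_r(x)}|\nabla_xU|^2dm .
\]

\subsection{Estimates for all solutions}

\begin{lemma}\label{lem:apriori}
We have $u\le Cd^s$, $cd^s\le C$ and $[\tilde U]_{C^s}\le C$. If $B_r(x)$
meets $\partial\Omega$, then $\int_{B_r(x)}|\nabla\tilde U|^2dm\le Cr^n$.
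\end{lemma}

\begin{proof}
Let $x\in\Omega$. In the ball of radius $d(x)$ about $x$, the function $u$ is
the sum of $c$ times the torsion function and of the Poisson integral of
nonnegative data. Use the explicit formulas for these at a point where the
ball touches $\partial\Omega$. The free boundary condition gives
$cd(x)^s+u(x)d(x)^{-s}\le C$. The H\"older bound follows by interior
estimates. The last assertion follows from $cu\le C$ and the Caccioppoli
inequality
\begin{equation}\label{eq:cacc}
 \int\eta^2|\nabla\tilde U|^2dm
 \le C\int\tilde U^2|\nabla\eta|^2dm+C\int_\Omega cu\,\eta^2 .\qedhere
\end{equation}
\end{proof}

We say that $\partial\Omega$ is \emph{flat} in $B_r(x)$, where
$x\in\partial\Omega$, if for some unit vector $e$
\[
 \{(z-x)\cdot e>\eps_0r\}\subset\Omega\subset\{(z-x)\cdot e>-\eps_0r\}
 \qquad\text{in }B_r(x)\cap\R^n .
\]
Here $\eps_0$ is the constant of the $\eps$-regularity theorem of \cite{DSS}.
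By that theorem and the higher regularity results of \cite{Lyu,BRW}, flatness
in $B_r(x)$ implies that $\partial\Omega\cap B_{r/2}(x)$ is a single graph,
with scale-invariant $C^k$ bounds for every $k$. It also implies $cr^s\le C$,
by Lemma~\ref{lem:apriori}, and $N(x,r)\ge1/C$, by \eqref{eq:expansion}.
Define
\[
 \rho(x)=\sup\{r:\ \partial\Omega\text{ is flat in }B_{r'}(x)
 \text{ for all }r'\le r\}>0 .
\]
Flatness in $B_r(x)$ gives $\rho(x)\ge r/C$. We have to prove that stability
in $B_R(x)$ gives $\rho(x)\ge R/C$.

\begin{lemma}\label{lem:quantum}
There is $K$ such that $\mu(B_{K\rho(x)}(x))\ge\rho(x)^{n-2}/K$ whenever
$x\in\partial\Omega$ and $\rho(x)<\infty$.
\end{lemma}

\begin{proof}
Otherwise there are solutions $u_k$ with $\rho_k(0)=1$ and
$\mu_k(B_k(0))\to0$. The constants $c_k$ are bounded, so along a subsequence
$U_k\to U$ locally uniformly. Near $0$ the free boundaries converge smoothly,
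and the limit satisfies the free boundary condition. By lower semicontinuity
and Lemma~\ref{lem:mu}, the limit $u$ is a nondecreasing function of
$x\cdot e$. Thus $\{u>0\}=\{x\cdot e>0\}$, and every compact subset of this
half-space is eventually contained in $\Omega_k$. By Lemma~\ref{lem:apriori},
$c_k\to0$. Hence $u=(x\cdot e)_+^s$ and $U=U_0$.

We claim that every compact subset of $\{x\cdot e<0\}$ is eventually disjoint
from $\Omega_k$. Near $0$, the sets $\Omega_k^c$ contain a fixed ball of
$\R^n$ with small radius $r_1$. Slide this ball within a compact connected
subset $E$ of $\{x\cdot e<0\}$. If it touched $\partial\Omega_k$ for the first
time at $z$, then the barrier for the exterior of a ball would give
\[
 1=\frac{u_k}{d^s}(z)\le Cr_1^{-s}\sup_{B_{r_1}(z)}U_k\le C_Er_1^s+o(1),
\]
since $U_0\le C_Ey^{2s}$ near $E$. This is false for small $r_1$, which proves
the claim. It follows that $\rho_k(0)\ge2$ for large $k$, a contradiction.
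\end{proof}

\subsection{Nondegeneracy of stable solutions}

\begin{proposition}\label{prop:nondeg}
There is $\delta_0>0$ such that $N(x,r)\ge\delta_0$ whenever
$x\in\partial\Omega$ and the solution is stable in $B_r(x)$.
\end{proposition}

\begin{proof}
We may take $x=0$ and $r=1$. Assume $N:=N(0,1)<\delta_0$. For
$z\in\partial\Omega\cap\overline B_{1/2}$, the lower bound for $N(z,\cdot)$ at
flat scales gives $\rho(z)^n\le CN$. By Vitali's lemma there are finitely many
disjoint balls $B_{K\rho_i}(z_i)\subset B_{3/4}$, with $\rho_i=\rho(z_i)$,
whose fivefold enlargements cover $\partial\Omega\cap\overline B_{1/2}$.
Lemma~\ref{lem:quantum} and \eqref{eq:mu} give
\begin{equation}\label{eq:packing}
 \sum_i\rho_i^{\,n-2}\le CN .
\end{equation}
If $n=2$ and $\delta_0$ is small, this is already a contradiction.

Let $n=3$. Merging intersecting balls, we cover
$\partial\Omega\cap\overline B_{1/2}$ by disjoint closed balls $B^j$, each
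meeting $\partial\Omega$, whose radii satisfy $\sum r_j\le CN$. Choose
$\tau\in(\frac14,\frac12)$ such that the sphere $\{|X|=\tau\}$ avoids the
doubled balls. Let $\zeta$ be the maximum of standard cutoffs, equal to $1$ on
those $B^j$ that lie in $B_\tau$ and supported in their doubles. The set
$(B_\tau\cap\R^3)\setminus\bigcup B^j$ is connected and does not meet
$\partial\Omega$. So there are two cases.

\emph{It is contained in $\Omega^c$.} Let $H$ solve $LH=0$ in $B_\tau$, with
$H=\tilde U$ on the spherical part of the boundary and $H=0$ on the flat part.
Then $\tilde U-H$ has least energy among functions with the same boundary
values, and $\zeta\tilde U$ is one of them. By Lemma~\ref{lem:apriori},
\[
 \int_{B_\tau}|\nabla(\tilde U-H)|^2dm\le C\sum r_j^3\le CN^3 .
\]

\emph{It is contained in $\Omega$.} Let $H$ solve $LH=0$ in $B_\tau$, with
$H=U$ on the spherical part and $y^{1-2s}H_y=0$ on the flat part. Then
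$0\le H\le C(1+c)$. The function $U$ has least energy among functions that
vanish on $\Omega^c$ and have the same data on the spherical part, and
$(1-\zeta)H$ is one of them. Hence
\[
 \int_{B_\tau}|\nabla(U-H)|^2dm\le\int|\nabla(\zeta H)|^2dm
 =\int H^2|\nabla\zeta|^2dm\le C(1+c)^2\sum r_j^{3-2s}\le C(1+c)^2N^{3-2s}.
\]
On $B_{1/8}\cap\R^3$ we have $u\le C$, and $H\ge c/C$ by Harnack's inequality.
The trace inequality gives $c\le C+C(1+c)N^{1/2}$. So $c\le C$ if $\delta_0$
is small.

In both cases $\int_{B_\tau}|\nabla_x(U-H)|^2dm\le CN^{3-2s}$. The horizontal
derivatives of $H$ solve the same equation, with the same condition on the
flat part. Therefore $|\nabla_xH|^2\le CN$ in $B_{1/8}$, and for
$\vartheta\le\frac18$
\[
 N(0,\vartheta)\le C\vartheta^{2-2s}N+C\vartheta^{-3}N^{3-2s}.
\]
Choosing first $\vartheta$ and then $\delta_0$ small, we get
$N(0,\vartheta)\le N/2$. By iteration $N(0,\vartheta^k)\to0$. This is
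impossible, since $N(0,r)\ge1/C$ for $r<\rho(0)$.
\end{proof}

\subsection{Limits of stable solutions}
Let $\mathcal C$ be the class of locally uniform limits $U$ of extensions
$U_k$ of solutions such that $0\in\partial\Omega_k$, $c_k\to0$, and $U_k$ is
stable in $B_{R_k}(0)$ with $R_k\to\infty$. The convergence is strong in
$H^1_{\rm loc}(dm)$, because
$\int\eta|\nabla U_k|^2dm=-\int U_k\nabla U_k\cdot\nabla\eta\,dm$ and the same
identity holds for $U$. We may assume that $\partial\Omega_k$ converges
locally in the Hausdorff sense to a closed set $F$. The class $\mathcal C$ is
closed under blow-up at points of $F$. We record three facts.

(a) Near a point of $\R^n\setminus F$, the function $U$ satisfies either the
Dirichlet or the Neumann condition, so $N(x,r)\to0$ as $r\to0$. At points of
$F$ we have $N(x,r)\ge\delta_0$ for all $r$, by
Proposition~\ref{prop:nondeg}. Thus $F$ is determined by $U$ and inherits its
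symmetries.

(b) The Weiss-type monotonicity formula of \cite{Al} uses only stationarity
under domain variations, so it holds for $U_k$. With Lemma~\ref{lem:apriori}
it gives, for $x\in\partial\Omega_k$ and $c_kR^s\le1$,
\begin{equation}\label{eq:weiss}
 \int_{B_R(x)}\frac{\big((X-x)\cdot\nabla U_k-sU_k\big)^2}{|X-x|^{n+2}}\,dm
 \le C .
\end{equation}
This bound passes to the limit. Hence every blow-up of $U$ at a point of $F$
is homogeneous of degree $s$.

(c) Call $x\in F$ \emph{regular} if some blow-up at $x$ is a positive multiple
of $U_0(z\cdot e,y)$, and \emph{singular} otherwise. Let $x$ be regular. By
(a), at a suitable fixed scale and for large $k$, the set $\partial\Omega_k$
lies in a thin strip near $x$. One side of the strip is in $\Omega_k$. The
other side is in $\Omega_k^c$, since otherwise Harnack's inequality would
prevent $u_k$ from being small there. So $\partial\Omega_k$ is flat at that
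scale. Near $x$ the convergence is then smooth, $U$ is a solution, and
stability passes to the limit away from the singular points.

\begin{lemma}\label{lem:federer}
The elements of $\mathcal C$ have no singular points.
\end{lemma}

\begin{proof}
Suppose that there is a singular point, and blow up there. If the resulting
cone has another singular point, blow up at that point, which adds a direction
of invariance. Repeating this, we reach a homogeneous $U\in\mathcal C$ which
depends only on $(x',y)$, with $x'\in\R^j$, and whose singular set is exactly
$\{x'=0\}$. By (a), $\nabla_xU\not\equiv0$, so $j\ge1$.

A homogeneous solution with the Neumann condition on all of $\{x'\ne0\}$ and
positive degree has an integer degree. With the Dirichlet condition its degree
is at least $2s$. So both conditions occur. If $j=1$, then $U$ is a multiple
of $U_0$. If $j\ge2$, then by (c) the cross-section is a solution with smooth
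non-empty free boundary away from the origin. It is stable, as one sees by
multiplying test functions by long cutoffs in the invariant direction.
Proposition~\ref{prop:cones} gives $U=U_0$. In both cases the origin is
regular, a contradiction.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:curvature}]
Take $x=0$, and assume first that $cR^s\le1$. If the bound $\rho(0)\ge R/C$
fails, there are solutions with $\rho_k(0)/R_k\to0$. Rescale them by the
length $\sqrt{\rho_k(0)R_k}$. After rescaling, $R_k\to\infty$, $c_k\to0$ and
$\rho_k(0)\to0$. A subsequence converges to an element of $\mathcal C$. By
Lemma~\ref{lem:federer} and (c), $\rho_k(0)$ is bounded below, a
contradiction.

It remains to prove that $cR^s\le C$, since we can then apply the first case
in $B_{R/C}$. Rescale so that $c=1$, and suppose that $R$ is large. By the
first case and Lemma~\ref{lem:apriori}, $1/C\le\rho\le C$ on
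$\partial\Omega\cap B_{R/2}$. The covering argument that gave
\eqref{eq:packing}, together with $N(0,R)\le C$, shows that this set is
covered by $CR^{n-2}$ unit balls. Since $d\le C$, we obtain
$|\Omega\cap B_{R/3}|\le CR^{n-2}$ and $0\le\tilde U\le C$. By
\eqref{eq:cacc},
\[
 N(0,R/4)\le C\,(R^{-2s}+R^{-2}).
\]
Proposition~\ref{prop:nondeg} now gives $R\le C$.

If the solution is stable in the whole half-space, let $R\to\infty$. Then
$c=0$ and $\partial\Omega$ is a hyperplane, so $u=d^s$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Functions with disjoint supports are orthogonal for $\cQ$. A solution of
finite index is therefore stable outside some ball. We may assume that
$0\in\partial\Omega$.

\emph{The free boundary is unbounded.} By Theorem~\ref{thm:curvature},
$c|x|^s\le C$ and $\rho(x)\ge|x|/C$ for all $x\in\partial\Omega$ with $|x|$
large. In particular $c=0$. Take $x_k\in\partial\Omega$ with
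$R_k=|x_k|\to\infty$. Along a subsequence, the functions
$R_k^{-s}U(R_k\,\cdot)$ converge locally uniformly, and their free boundaries
converge smoothly away from the origin. There the limit is a stable solution,
and its free boundary meets the unit sphere. It is homogeneous of degree $s$,
by \eqref{eq:weiss} with $R=\infty$. By Proposition~\ref{prop:cones} it is a
half-space solution. Hence $\partial\Omega$ is flat in $B_{R_k}(0)$ for large
$k$. Thus $\partial\Omega\cap B_{R_k/2}(0)$ is a single graph with curvature
at most $C/R_k$. Letting $k\to\infty$, we see that $\Omega$ is a half-space.
This is case (i).

\emph{The set $\Omega$ is bounded.} Then $c>0$ by the maximum principle. Fall
and Jarohs \cite{FJ} proved that a bounded $C^2$ open set on whose boundary
the torsion function has constant quotient by $d^s$ is a ball. This is case
(ii).

\emph{The set $\Omega^c$ is bounded.} Then $c=0$ by Lemma~\ref{lem:apriori}.
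The measure $w=-(-\Delta)^su$ is nonnegative and has compact support. The sum
of $u$ and the Riesz potential of $w$ is $s$-harmonic in $\R^n$ and grows
sublinearly, so it is a constant $a>0$. Thus $a-u$ is $s$-harmonic in
$\Omega$, takes values in $(0,a)$ there, equals $a$ outside $\Omega$, tends to
zero at infinity, and has constant fractional normal derivative. Soave and
Valdinoci \cite{SV} proved that in this situation $\Omega^c$ is a ball. This
is case (iii).

In the last two cases $\Omega$ need not be connected, since the strong maximum
principle used for moving planes is nonlocal. As $n\ge2$, the three cases are
exhaustive, and the proof is complete. \qed

\end{document}
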